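# The multiphase Muskat problem up to contact: uniform well-posedness, absence of splash, and the sharp-interface limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-dimensional Rayleigh–Taylor stable Muskat problem with arbitrary viscosities is well posed for large smooth data, on a time interval independent of the number of fluids and of the distances between the interfaces. The interfaces may touch or partly coincide. We also prove that interfaces bounded in $H^3$ cannot collide, whatever the viscosities. Finally, we derive the stable Muskat problem from the incompressible porous media equation with a thin transition layer, on the whole interval where the Muskat solution is smooth and stable.

## 1. Introduction

Let $X=\mathbb R$ or $\mathbb T$. With gravity and permeability normalized, the incompressible porous media (IPM) system on $X\times\mathbb R$ is
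$$
\mu u=-\nabla p-\rho e_2,\quad \operatorname{div}u=0,\quad \rho_t+\operatorname{div}(\rho u)=\mu_t+\operatorname{div}(\mu u)=0,\quad u(t)\in L^2. \tag{1.1}
$$
Divergence-free and curl-free fields are orthogonal in $L^2$, so $\rho$ and $\mu$ determine at most one $u$.

In the multiphase Muskat problem there are $N$ interfaces $f_1\le\dots\le f_N$. We write $f_j=c_j+g_j$ with constants $c_1\le\dots\le c_N$, taken to be zero on $\mathbb T$. Fluid $j\in\{0,\dots,N\}$ has constant density $\rho_j$ and viscosity $\mu_j$. It fills $\{f_j<y<f_{j+1}\}$, where $f_0=-\infty$ and $f_{N+1}=\infty$. With $u=(-\Psi_y,\Psi_x)$, the interfaces move by
$$
\partial_tf_j=F_j:=\partial_x\big[\Psi(x,f_j(x))\big]. \tag{1.2}
$$
This is the usual kinematic condition, written so that it makes sense at contact points.

Put $m_j=|\rho_{j-1}-\rho_j|+|\mu_{j-1}-\mu_j|$. We always assume
$$
M^{-1}\le\mu_j\le M,\qquad \sum_j m_j\le M .
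$$
The Rayleigh–Taylor condition, in quantitative form, is
$$
\rho_{j-1}-\rho_j+(\mu_{j-1}-\mu_j)F_j\ \ge\ m_j/M\qquad(1\le j\le N). \tag{1.3}
$$

### Previous results

**Separated interfaces.** Bierler and Matioc [2, 3] proved local well-posedness for three fluids in subcritical Sobolev spaces, with estimates that depend on the distance between the interfaces. For unordered viscosities they verified solvability of the velocity equation only for small interfaces, and left open whether smallness is needed. Wang [14] proved decay near flat separated layers of equal viscosity.

**Thin layers and contact.** Castro and Zou [7] obtained a lifespan independent of the width $\sigma$ of the middle layer. They treat three fluids of equal viscosity, in analytic spaces, with a layer whose thickness is everywhere comparable to $\sigma$.

Zlatoš [15] proved well-posedness for one interface touching a flat bottom, again with equal viscosities. By reflection, this is the case $N=2$, $f_1=-f_2$ with equal density jumps. He also proved that arbitrarily small data of this kind blow up [16].

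**Collisions.** For equal viscosities, Córdoba and Gancedo [8] excluded collisions along an arc. Gancedo and Strain [12] excluded pointwise collisions ("splashes") under a curvature bound. Splashes do occur in the one-phase problem [6]. As noted in [3], collisions in the multiphase problem had been treated only for equal viscosities.

**Diffuse interfaces.** For a transition layer of width $\epsilon$, the classical IPM theory [9] gives a lifespan that tends to zero with $\epsilon$. We know of no earlier derivation of the Muskat problem from such layers for general smooth interfaces.

### New results

For a function space $\mathcal X$ on $X$, let
$$
\mathcal N_{\mathcal X}=\|g_1\|_{\mathcal X}+\sum_{j<N}\big(c_{j+1}-c_j+\|g_{j+1}-g_j\|_{\mathcal X}\big).
$$
A solution is *smooth* if $g_j\in C^1([0,T];H^k)$ for all $j,k$.

**Theorem 1 (well-posedness up to contact).** *Let the initial interfaces satisfy $f_1\le\dots\le f_N$, $g_j\in W^{r,1}(X)$ for all $r$, $\mathcal N_{W^{15,1}}\le M$, and (1.3). Then (1.2) has a unique smooth solution on $[0,T]$, where $T>0$ depends only on $M$. On this interval $\mathcal N_{H^5}\le C(M)$, and (1.3) holds with $C(M)$ in place of $M$.*

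There is no smallness assumption, no ordering of the viscosities, and no lower bound on the gaps. By [16], $T$ cannot be infinite in general, even for small data.

**Theorem 2 (no splash).** *Let $g_j\in C([0,T);H^3)$ solve (1.2), with $\mathcal N_{H^3}\le M$ on $[0,T)$. Then each gap $d_j=f_{j+1}-f_j$ satisfies*
$$
e^{-Ct}\inf d_j(0)\le\inf d_j(t)\le e^{Ct}\inf d_j(0),\qquad C=C(M).
$$

Theorem 2 does not use (1.3), and it applies to the solutions of [3]. Its $H^3$ hypothesis is slightly stronger than the curvature bound used in [12] for equal viscosities.

**Theorem 3 (sharp-interface limit).** *Let $X=\mathbb T$ and $N=1$, and let $f$ be a smooth solution satisfying (1.3) on $[0,T]$. Let $\chi$ be Lipschitz and nondecreasing, equal to $0$ for $s\le-1$ and to $1$ for $s\ge1$. For small $\epsilon>0$, the system (1.1) with initial data*
$$
(\rho,\mu)=(\rho_0,\mu_0)+\chi\Big(\frac{y-f(0,x)}{\epsilon}\Big)(\rho_1-\rho_0,\ \mu_1-\mu_0)
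$$
*has a spatially Lipschitz solution on all of $[0,T]$. The curves $y=f(0,x)+\epsilon s$, $|s|\le1$, are transported to graphs $y=h^\epsilon(t,x,s)$. For all $k$ and all $\alpha<1/2$,*
$$
\epsilon/C\le\partial_sh^\epsilon\le C\epsilon,\qquad \sup_{t\le T,\ |s|\le1}\|h^\epsilon(t,\cdot,s)-f(t)\|_{H^k}\le C_{k,\alpha}\,\epsilon^\alpha .
$$

### Method

We describe the fluid by material graphs $y=h(t,x,s)$. Such isopycnal coordinates are used for IPM in [1]. We allow their Jacobian $J=h_s$ to vanish, so that sharp interfaces, contacts and continuous stratifications all obey one system. The proof has three ingredients.

1. We prove an elliptic estimate that needs only $J\ge0$. For a fixed number of interfaces, distance-independent estimates are due to Li and Vogelius [13] and, at higher order, to Dong and Xu [10]. Like them we use Glaeser's inequality, but our argument is different and is uniform in the number of interfaces.
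2. We find an energy whose principal dissipation is exactly the Rayleigh–Taylor coefficient. It is related to the entropy $\int J\log J$ of the thin-film Muskat system [11].
3. To avoid dividing by $J$, we write $J=|\phi|^2$ with a regular *vector* $\phi$, using a theorem of Bony [4], and transport $\phi$ as a half-density.

## 2. One system for all stratifications

We write $\partial=\partial_x$. The norm of $H^r(X)$ at fixed $s$ is $|\cdot|_r$, the norm of $L^2(\mathbb R_s;H^r(X))$ is $\|\cdot\|_r$, and $\|\cdot\|=\|\cdot\|_0$. Set
$$
Y^k=L^2_sH^k_x\cap L^\infty_sH^k_x,\qquad \|\eta\|_{Z^k}=\|\eta\|_{Y^{k+1}}+\|\eta_s\|_{Y^k}.
$$

A *profile* consists of Lipschitz functions $\rho,\mu,\bar h$ of $s\in\mathbb R$, where $\bar h$ is nondecreasing and $m:=|\rho'|+|\mu'|$ is supported in $[-1,1]$. A *configuration* is a function $\eta(x,s)$ such that $h=\bar h+\eta$ satisfies $J:=h_s\ge0$. Put $\theta=h_x$. The configuration has *size at most $M$* if $\|\eta\|_{Z^3}\le M$ and
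$$
m+\bar h'\le M,\qquad M^{-1}\le\mu\le M,\qquad J\ge M^{-1}\ \text{ for }|s|>1. \tag{2.1}
$$

For a velocity $u=(V,w)$ depending on $(x,s)$, put $F=w-\theta V$ and $G=\mu(V+\theta w)$. We study
$$
F_s+(JV)_x=0,\qquad G_s-(\mu Jw)_x=-\rho'\theta,\qquad u\in L^2(dx\,ds), \tag{2.2}
$$
$$
\eta_t=F. \tag{2.3}
$$
These equations imply
$$
J_t+(JV)_x=0. \tag{2.4}
$$
The Rayleigh–Taylor condition becomes
$$
-\rho'-\mu'F\ge m/M. \tag{RT$_M$}
$$
A solution is *smooth* if $\eta\in C^1([0,T];Z^k)$ for all $k$. For initial data we use the norms
$$
[\eta]_k=\|\eta\|_{Z^k}+\operatorname*{ess\,sup}_{|s|\le1}\|\eta_s\|_{W^{2k+1,1}(X)}.
$$

**Theorem 4.** *Let $\eta^0$ have size at most $M$ and satisfy $(\mathrm{RT}_M)$. Assume $[\eta^0]_7\le M$ and $[\eta^0]_k<\infty$ for all $k$. Then (2.2)–(2.3) has a unique smooth solution on $[0,T(M)]$. It has size at most $4M$, satisfies $(\mathrm{RT}_{4M})$, and obeys*
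$$
\|\eta(t)\|_{Z^{k-2}}\le C(k,M,[\eta^0]_k)\qquad(k\ge7).
$$

**Return to physical variables.** Equations (2.2) say that the forms
$$
w\,dx-V\,dh\qquad\text{and}\qquad\mu V\,dx+(\mu w+\rho)\,dh \tag{2.5}
$$
are closed. Almost every point $(x,y)$ has exactly one preimage under $(x,s)\mapsto(x,h)$, and $dy=J\,ds$. Thus $u,\rho,\mu$ define functions of $(x,y)$.

For a test function $\varphi$, let $\hat\varphi=\varphi(t,x,h)$. Then
$$
J\varphi_x=J\hat\varphi_x-\theta\hat\varphi_s,\qquad J\varphi_y=\hat\varphi_s,\qquad \varphi_t+u\cdot\nabla\varphi=\hat\varphi_t+V\hat\varphi_x,
$$
where the last identity uses (2.3). Hence (2.2) gives incompressibility and Darcy's law, and (2.4) gives the transport equations in (1.1).

The function $\Psi(x,h)$ and a local primitive of the first form in (2.5) have the same $s$-derivative. They also have the same $x$-derivative for $s>1$, where the change of variables is bi-Lipschitz. Therefore $F=\partial_x[\Psi(x,h)]$ for all $s$.

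**Encoding interfaces.** Divide $[-1,1]$ into consecutive intervals $I_1,L_1,I_2,\dots,L_{N-1},I_N$.

- On $I_j$, set $h=f_j$ and interpolate $(\rho,\mu)$ linearly from fluid $j-1$ to fluid $j$.
- On $L_j$, set $(\rho,\mu)=(\rho_j,\mu_j)$ and interpolate $h$ linearly from $f_j$ to $f_{j+1}$.
- For $s\ge1$ and $s\le-1$ respectively, with $\lambda\ge1+2\max_j\|g_j\|_\infty$, set
$$
h=c_N+s-1+g_Ne^{-(s-1)/\lambda},\qquad h=c_1+s+1+g_1e^{(s+1)/\lambda}. \tag{2.6}
$$

The function $\bar h$ is obtained by putting all $g_j=0$. Choose the lengths of $I_j$ and $L_j$ proportional to
$$
N^{-1}+m_j\qquad\text{and}\qquad N^{-1}+c_{j+1}-c_j+\|g_{j+1}-g_j\|_{\mathcal X}.
$$
If $\mathcal N_{\mathcal X}\le M$, then $m$, $\bar h'$, $\|\eta\|_{\mathcal X}$ and $\|\eta_s\|_{\mathcal X}$ are bounded by $C(M)$, uniformly in $s$ and $N$. Also $J\ge1/2$ for $|s|>1$, and $(\mathrm{RT}_M)$ is exactly (1.3).

**Standard tools.** We use the following three facts.

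- *Glaeser's inequality.* If $J\ge0$, then $J_x^2\le2\|J_{xx}\|_\infty J$. Thus $\sqrt J$ is Lipschitz in $x$.
- *Calderón's commutator theorem* [5]. Let $H$ be the Hilbert transform and $\Lambda=H\partial=|\partial|$. On $\mathbb R$ and on $\mathbb T$, $\|[\Lambda,a]\|_{L^2\to L^2}\le C\|a_x\|_\infty$.
- *Moser's product estimate.* Let $\{a,b,\dots\}_n$ denote a constant-coefficient combination of products $\partial^ia\,\partial^jb\cdots$ with $i+j+\dots=n$. If the entries are bounded, then
$$
\|\{a,b,\dots\}_n\|_l\le C\big(\|a\|_{n+l}+\|b\|_{n+l}+\cdots\big), \tag{2.7}
$$
where $C$ depends on their sup norms.

## 3. Elliptic estimates with a vanishing Jacobian

In this section we assume (2.1) and $\|\eta\|_{Y^3}+\|\eta_s\|_{Y^3}\le M$. Then $\theta$, $\theta_x$, $J$ and $(\sqrt J)_x$ are bounded. Constants depend only on $M$ and $k$.

Define
$$
\mathcal Lv=\Big((v_2-\theta v_1)_s+(Jv_1)_x,\ \ \big(\mu(v_1+\theta v_2)\big)_s-(\mu Jv_2)_x\Big).
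$$
Since $\theta_s=J_x$, we also have
$$
\mathcal Lv=\big(\partial_sv_2-\theta\,\partial_sv_1+J\partial v_1,\ \ (\mu v_1)_s+\theta(\mu v_2)_s-\mu J\partial v_2\big). \tag{3.1}
$$
Let $Sv=(v_2-\theta v_1,\ \mu(v_1+\theta v_2))$. The matrices $S$ and $S^{-1}$ are bounded and Lipschitz. With $\mathcal P=S^{-1}\mathcal L$, system (2.2) reads
$$
\mathcal Pu=u_s-JA(\theta)u_x-\frac{\mu'}{\mu}B(\theta)u=\frac{\rho'}{\mu}b(\theta), \tag{3.2}
$$
where $A,B,b$ are fixed smooth functions and $b(0)=0$.

**Lemma 5.** *For $v\in H^1(X\times\mathbb R)$,*
$$
\|v\|_{Y^0}+\|\sqrt Jv\|_{1/2}\le C\big(\|\mathcal Lv\|+\|\sqrt Jv\|\big).
$$

*Proof.* Put $W=Sv$, $q=\mathcal Lv$, $\beta=\sqrt{J/(1+\theta^2)}$ and $U=\beta W$. The function $\beta$ is Lipschitz in $x$, and
$$
\partial_sW_1=-\partial\big(\beta(U_2/\mu-\theta U_1)\big)+q_1,\qquad \partial_sW_2=\partial\big(\beta(\mu U_1+\theta U_2)\big)+q_2 .
$$
Write $e=(|U|_0+|q|_0)|W|_0$, and let $\langle\cdot,\cdot\rangle$ be the scalar product of $L^2(X)$. Commuting $\beta$ with $\Lambda$ gives
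$$
\frac d{ds}\langle HW_1,W_2\rangle=-\langle U_2/\mu-\theta U_1,\Lambda U_2\rangle-\langle\mu U_1+\theta U_2,\Lambda U_1\rangle+O(e).
$$
The terms containing $\theta$ add up to $\langle U_1,[\theta,\Lambda]U_2\rangle=O(e)$. Since $\mu$ does not depend on $x$, integration in $s$ yields $\|U\|_{1/2}^2\le C\int e\,ds$.

Next write the equations as $W_s=\partial(\beta\mathsf KU)+q$, with a matrix $\mathsf K$ that is Lipschitz in $x$. Since $\beta W_x=U_x-\beta_xW$,
$$
\frac12\frac d{ds}|W|_0^2=-\langle\mathsf KU,U_x\rangle+O(e)=O\big(|U|_{1/2}^2+e\big).
$$
Consequently
$$
\sup_s|W|_0^2+\|U\|_{1/2}^2\le C(\|U\|+\|q\|)\,\|W\|.
$$
By (2.1), $\|W\|\le C(\sup_s|W|_0+\|U\|)$. Young's inequality finishes the proof. ∎

**Proposition 6.**

(a) *System (2.2) has a unique solution, and $\|u\|_{Y^2}+\|u_s\|_{Y^1}\le C$.*

(b) *If $\eta\in Z^k$ has size at most $M$ and $k\ge3$, then*
$$
\|u\|_{Y^k}\le C\big(1+\|\eta\|_k+\|\eta_s\|_k+\|(J+m)\partial^{k+1}\eta\|\big).
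$$

(c) *Let $\eta,\tilde\eta$ have size at most $M$ and the same $\rho,\mu$. Put $\xi=\eta-\tilde\eta$ and $\zeta=h-\tilde h$, so that $\zeta-\xi$ is the difference of the two functions $\bar h$. Then*
$$
\|u-\tilde u\|_{Y^0}\le C\mathsf d,\qquad \mathsf d=\|\xi\|+\|\xi_s\|+\|(J+m)\xi_x\|+\|\zeta-\xi\|_{W^{1,\infty}}.
$$

*Proof.* **Uniqueness.** In the $(x,s)$ variables, $(JV,F)$ is divergence-free and $(G,\mu Jw-\rho'\eta)$ is curl-free. Their orthogonality gives
$$
\iint\mu J|u|^2=\iint\rho'\eta F. \tag{3.3}
$$
For the difference $v$ of two solutions, the same argument gives $Jv=0$. Then $(Sv)_s=0$, and $v\in L^2$ forces $v=0$.

**Existence and bounds.** Suppose first that $\inf J>0$ and $\eta\in Z^k$ for all $k$. The map $(JV,F)\mapsto(G,\mu Jw)$ is then a uniformly positive matrix. The Lax–Milgram theorem on divergence-free $L^2$ fields gives a solution. Difference quotients in $x$ and the equations show that $\partial^ku\in H^1(X\times\mathbb R)$ for every $k$.

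We now derive bounds independent of $\inf J$. Lemma 5 and (3.3) give $\|u\|_{Y^0}\le C(1+\|u\|^{1/2})$, so $\|u\|_{Y^0}\le C$. Differentiating (3.2) gives
$$
\mathcal P\partial^ku=k(JA)_x\partial^ku+q_k,
$$
$$
q_k=\{(JA)_{xx},u_x\}_{k-2}+\frac{\mu'}\mu\{B_x,u\}_{k-1}+\frac{\rho'}\mu\partial^kb,
$$
where the first term of $q_k$ is absent for $k=1$. Glaeser's inequality gives $|(JA)_x|\le C\sqrt J$. Bounded Lipschitz functions are multipliers on $H^{-1}$, so interpolation gives, for every $\delta>0$,
$$
\|\sqrt J\partial^ku\|\le\delta\|\sqrt J\partial^ku\|_{1/2}+C_\delta\|u\|_{k-1}.
$$
Lemma 5 therefore implies
$$
\|\partial^ku\|_{Y^0}\le C(\|q_k\|+\|u\|_{k-1}).
$$

Clearly $\|q_1\|\le C$. Since $(JA)_{xx}$ and $B_{xx}$ are bounded in $L^\infty_sL^2_x$,
$$
\|q_2\|\le C\big(1+\|u\|_{L^2_sW^{1,\infty}_x}\big)\le\delta\|u\|_2+C_\delta .
$$
This bounds $u$ in $Y^2$, and (3.2) then bounds $u_s$ in $Y^1$.

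Under the hypotheses of (b), $(JA)_{xx}$ and $u_x$ are bounded. In $\partial^k(JA)$, the derivative $\partial^k\theta$ occurs only in $JA'(\theta)\partial^k\theta$. As $m$ depends only on $s$, Moser's estimate gives
$$
\|q_k\|\le C\big(\|u\|_{k-1}+\|\eta\|_k+\|\eta_s\|_k+\|(J+m)\partial^k\theta\|\big).
$$
Induction on $k$ proves (b).

For general $\eta$, mollify in $x$ and replace $\bar h$ by $\bar h+\delta\ell$, where
$$
\ell(s)=\max(-1,\min(s,1)).
$$
A weak limit of the resulting velocities solves (2.2) and obeys the same bounds.

**Proof of (c).** For $v=u-\tilde u$,
$$
\mathcal Pv=(JA-\tilde J\tilde A)\tilde u_x+\frac{\mu'}\mu(B-\tilde B)\tilde u+\frac{\rho'}\mu(b-\tilde b),
$$
so $\|\mathcal Lv\|\le C\mathsf d$. Subtract the two versions of the fields used for (3.3), and correct them by the rotated gradient of $\tilde V\zeta$ and the gradient of $\mu\tilde w\zeta$. This shows that
$$
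\big(Jv_1-\tilde V_s\zeta,\ \ v_2-\theta v_1+\tilde V_x\zeta\big)
$$
is divergence-free and that
$$
\big(\mu(v_1+\theta v_2)-\mu\tilde w_x\zeta,\ \ \mu Jv_2-(\mu\tilde w)_s\zeta-\rho'\xi\big)
$$
is curl-free. The functions $\tilde u,\tilde u_x,\tilde u_s$ are bounded in $L^2\cap L^\infty$, so orthogonality gives $\|\sqrt Jv\|^2\le C\mathsf d(\|v\|+\mathsf d)$. Now apply Lemma 5. ∎

For configurations of size at most $M$ we record two consequences:
$$
\|F\|_{Z^{k-1}}+\|u_s\|_{Y^{k-1}}\le C(1+\|\eta\|_{Z^k})\qquad(k\ge3), \tag{3.4}
$$
$$
\|F-\tilde F\|_{L^\infty}\le C\big(\|\xi\|_{Z^3}+\|\zeta-\xi\|_{W^{1,\infty}}\big)^{1/2}. \tag{3.5}
$$
The first follows from (b) and the equations. The second follows from (a), (c) and interpolation in $x$.

## 4. The energy estimate

Put $\Gamma=-\rho'-(\mu w)_s$. By (3.1), system (2.2) can be written as
$$
(\mu w)_s-\theta(\mu V)_s=\mu'F-\mu JV_x,\qquad(\mu V)_s-\mu Jw_x=\theta\Gamma. \tag{4.1}
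$$
Eliminating $(\mu V)_s$ gives
$$
\Gamma=R+JK,\qquad R=\frac{-\rho'-\mu'F}{1+\theta^2},\qquad K=\frac{\mu(V_x-\theta w_x)}{1+\theta^2}. \tag{4.2}
$$
The Rayleigh–Taylor condition says that $R\ge cm$ for some $c>0$.

Let $\eta$ be a smooth solution of size at most $M$, and let $D=\partial_t+V\partial$. By Proposition 6, the functions $u$, $\theta$, $J$ and their first two $x$-derivatives are bounded.

Suppose $J(0)=|\phi^0|^2$ for a vector-valued function $\phi^0$ that is Lipschitz in $x$. For each $s$, solve
$$
D\phi=-\tfrac12V_x\phi,\qquad\phi(0)=\phi^0. \tag{4.3}
$$
By (2.4), $J=|\phi|^2$ at all times.

The next lemma will be applied both to derivatives and to differences of solutions. In both cases $\xi$, $v$ and their $x$-derivatives lie in $H^1(X\times\mathbb R)$, and $\psi,D\psi\in L^2$. This justifies the computations.

**Lemma 7.** *Suppose that*
$$
\begin{aligned}
D\xi&=v_2-\theta v_1+r_0, & D\psi&=-\phi\,\partial v_1+r_1,\\
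\xi_s&=\phi\cdot\psi+r_2, & (\mathcal Lv)_2&=R_*\xi_x+\sqrt J\,a_1+m\,a_2+a_3,
\end{aligned}
$$
*where $R_*\ge cm$ with $c>0$. Define*
$$
E=\iint\Big(\mu|\phi\,\xi_x-\theta\psi|^2+\mu|\psi|^2+\xi^2\Big)\ \simeq\ \|\sqrt J\xi_x\|^2+\|\psi\|^2+\|\xi\|^2 .
$$
*Let $Q\ge\sqrt E$ and $Q_+=Q+\|\sqrt m\,\xi_x\|$, and assume*
$$
\|r_2\|_1+\|a_2\|\le CQ,
$$
$$
\|v\|+\|r_0\|+\|\sqrt J\partial r_0\|+\|r_1\|+\|a_1\|+\|a_3\|_1\le CQ_+ .
$$
*Then $E'\le CQ^2$.*

*Proof.* The function $D\theta=w_x-\theta V_x$ is bounded, and
$$
D\xi_x=\partial v_2-\theta\,\partial v_1-\theta_xv_1-V_x\xi_x+\partial r_0 .
$$
In $D(\phi\xi_x-\theta\psi)$ the terms containing $\partial v_1$ cancel, leaving $\phi\,\partial v_2+O_{L^2}(Q_+)$. Hence
$$
\tfrac12E'=\iint\Big(\mu J\xi_x\,\partial v_2-\mu(\phi\cdot\psi)(\partial v_1+\theta\,\partial v_2)\Big)+O(QQ_+).
$$
Put $\tau=\mu(v_1+\theta v_2)$. Since $|J_x|\le C\sqrt J$ and $\theta_x$ is bounded, this equals
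$$
\iint\Big(\xi_x(\mu Jv_2)_x-(\xi_s-r_2)\tau_x\Big)+O(QQ_+).
$$
We have $\iint\xi_s\tau_x=\iint\xi_x\tau_s$ and $|\iint r_2\tau_x|\le C\|r_2\|_1\|v\|$. Therefore
$$
\tfrac12E'=-\iint\xi_x(\mathcal Lv)_2+O(QQ_+)\le-c\|\sqrt m\,\xi_x\|^2+CQQ_+ ,
$$
where the term with $a_3$ was integrated by parts in $x$. Young's inequality concludes the proof. ∎

**Proposition 8 (a priori bounds).** *Let $\eta$ be a smooth solution on $[0,T]$, $T\le1$, of size at most $M$ and satisfying $(\mathrm{RT}_M)$. Let $k\ge7$, and suppose $J(0)=|\phi^0|^2$ with*
$$
\|\eta(0)\|_{Z^k}+\|\phi^0_x\|_{Y^{k-1}}\le M_k .
$$
*Then $\|\eta(t)\|_{Z^{k-2}}\le C(k,M,M_k)$ on $[0,T]$.*

*Proof.* The equation $D\phi_x=-\frac32V_x\phi_x-\frac12V_{xx}\phi$ bounds $\phi_x$ in $L^2\cap L^\infty$. We apply Lemma 7 with
$$
\xi=\partial^k\eta,\qquad\psi=2\partial^k\phi,\qquad v=\partial^ku,\qquad Q^2=1+E .
$$
Interpolation, the identity $J_x=2\phi\cdot\phi_x$ and Proposition 6(b) give
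$$
\|\eta\|_k+\|\phi_x\|_{k-1}+\|\eta_s\|_k+\|u\|_{Y^{k-1}}\le CQ,\qquad\|u\|_k+\|K\|_{k-1}\le CQ_+ . \tag{4.4}
$$

Differentiating (2.3), (4.3) and $J=|\phi|^2$ gives the first three equations of the lemma, with
$$
r_0=\{V_x,\theta_x\}_{k-2},\qquad\partial r_0=-kV_x\xi_x+\{V_{xx},\theta_x\}_{k-2},
$$
$$
r_1=\{V_x,\phi_x\}_{k-1},\qquad r_2=\{\phi_x,\phi_x\}_{k-2}.
$$
These obey the required bounds by (2.7) and (4.4).

Next apply $\partial^k$ to the second equation in (4.1). Since $\partial^k\Gamma=-(\mu v_2)_s$,
$$
(\mathcal Lv)_2=\Gamma\xi_x+\sum_{j=1}^{k-1}\binom kj\partial^j\theta\,\partial^{k-j}\Gamma+\mu[\partial^k,J]w_x .
$$
Insert $\Gamma=R+JK$ and $\partial^kJ=\phi\cdot\psi+r_2$. This gives the fourth equation, with $R_*=R$ and
$$
\begin{aligned}
\sqrt J\,a_1&=JK\xi_x+J\{\theta_x,K_x\}_{k-2}+J_x\{\theta_x,K\}_{k-2}+k\mu J_xv_2+\mu w_x\,\phi\cdot\psi,\\
m\,a_2&=\{\theta_x,R_x\}_{k-2},\\
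a_3&=\{\theta_x,J_{xx},K\}_{k-3}+\mu\{J_{xx},w_{xx}\}_{k-3}+\mu w_xr_2 .
\end{aligned}
$$
Since $|J_x|+|\phi|\le C\sqrt J$, estimates (2.7) and (4.4) give $\|a_1\|+\|a_3\|_1\le CQ_+$. The function $R$ is a combination, with coefficients $\rho'(s)$ and $\mu'(s)$, of smooth functions of $(\theta,u)$. Thus
$$
\|a_2\|\le C(\|\theta\|_{k-1}+\|u\|_{k-1})\le CQ.
$$

Lemma 7 and Gronwall's inequality now bound $E$. By (4.4) and Sobolev embedding in $s$, we obtain bounds for $\|\eta\|_{Y^k}$, $\|\eta_s\|_k$ and $\|u\|_{Y^{k-1}}$. Finally, for each $s$,
$$
\partial_t\eta_s+(V\eta_s)_x=-\bar h'V_x .
$$
The usual $H^{k-2}$ transport estimate bounds $\eta_s$ in $L^\infty_sH^{k-2}_x$. ∎

**Proposition 9 (stability).** *Let $\eta,\tilde\eta$ be smooth solutions of size at most $M$ with the same profile, and let $\tilde\eta$ satisfy $(\mathrm{RT}_M)$. Put $\xi=\eta-\tilde\eta$ and*
$$
\mathcal D=\|\xi\|+\|\sqrt J\xi_x\|+\big\|\sqrt J-\sqrt{\tilde J}\big\| .
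$$
*Then $\mathcal D(t)\le Ce^{Ct}\mathcal D(0)$, with $C=C(M)$.*

*Proof.* We may assume $\mathcal D(0)<\infty$. Take $\phi=\sqrt J$ and $\tilde\phi=\sqrt{\tilde J}$, which are Lipschitz in $x$. Set $\psi=2(\phi-\tilde\phi)$, $v=u-\tilde u$ and $Q^2=E\simeq\mathcal D^2$. Subtracting the equations gives
$$
r_0=\xi_xv_1,\qquad r_1=-\tfrac12\tilde V_x\psi-2\tilde\phi_xv_1,\qquad r_2=-\tfrac14\psi^2,
$$
and
$$
(\mathcal Lv)_2=\tilde\Gamma\xi_x+\mu\tilde w_x\xi_s=\tilde R\xi_x+J\tilde K\xi_x+(\mu\tilde w_x-\tilde K\xi_x)(\phi\psi+r_2).
$$
The functions $\xi_x$, $v$, $\psi$ and $\mu\tilde w_x-\tilde K\xi_x$ are bounded together with their first $x$-derivatives. Proposition 6(c) gives $\|v\|\le CQ_+$. Thus Lemma 7 applies with $R_*=\tilde R$ and $a_2=0$. ∎

## 5. Proof of Theorem 4

Bony's theorem [4, Théorème 1] states that a nonnegative $C^{2k}$ function on an open interval is a sum of two squares of $C^k$ functions. We need a quantitative version.

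**Lemma 10.** *Let $k\ge1$, let $c\ge0$ be a constant, and let $g\in W^{2k+1,1}(X)$ satisfy $c+g\ge0$. Then $c+g=|\phi|^2$ for some $\phi:X\to\mathbb R^6$ with*
$$
|\phi_x|_{k-1}^2\le C_k\|g\|_{W^{2k+1,1}} .
$$

*Proof.* We first claim that every nonnegative $p\in C^{2k}(\mathbb R)$ supported in $[1/3,2/3]$ equals $|\varphi|^2$ for some $\varphi\in C^k(\mathbb R;\mathbb R^2)$ with $\|\varphi^{(k)}\|_\infty^2\le C_k\|p\|_{C^{2k}}$.

If not, homogeneity gives functions $p_n$ with $\|p_n\|_{C^{2k}}\le1/n$, all of whose representations satisfy $\|\varphi^{(k)}\|_\infty\ge n$. The function
$$
\sum_n2^{-2kn}p_n(2^nx-1)
$$
is nonnegative and of class $C^{2k}$, because its terms have disjoint supports and $C^{2k}$ norms tending to zero. By Bony's theorem it equals $|\Phi|^2$, with $\Phi\in C^k$ compactly supported. The functions $2^{kn}\Phi(2^{-n}(y+1))$, restricted to $0\le y\le1$ and extended by zero, represent $p_n$ and have uniformly bounded $k$-th derivatives. This contradiction proves the claim. The lower derivatives of $\varphi$ are also controlled, since $\varphi$ vanishes wherever $p$ does.

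Choose translates $\chi_i$ of a smooth bump function such that $\sum\chi_i^2=1$ and only consecutive supports meet. On $\mathbb T$, use four of them. Put
$$
a_i=\|g\|_{C^{2k}(\operatorname{supp}\chi_i)},\qquad b_i=\sqrt{(c-a_i)_+}.
$$
Then $\sum a_i\le C\|g\|_{W^{2k+1,1}}$, $|b_i-\sqrt c|^2\le a_i$, and
$$
c+g=\sum_i\chi_i^2\big(g+\min(c,a_i)\big)+\Big(\sum_i\chi_i^2b_i\Big)^2+\Big(\sum_i\chi_i\chi_{i+1}(b_i-b_{i+1})\Big)^2 .
$$
Each term in the first sum is nonnegative and has $C^{2k}$ norm at most $Ca_i$. Apply the claim to these terms, and group even and odd $i$ separately. This gives four components of $\phi$. The last two squares give the other two, and $|\phi_x|_{k-1}^2\le C\sum a_i$. ∎

Fix $k$ and apply the lemma to $J^0=\bar h'+\eta^0_s$ for each $|s|\le1$. The choice can be made measurable in $s$. Indeed, the functions obeying fixed bounds on $\|\phi\|_\infty$ and $|\phi_x|_{k-1}$ form a compact metric space under local uniform convergence. The continuous map $\phi\mapsto|\phi|^2$ therefore has a Borel right inverse on its image.

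For $|s|>1$, use $(\sqrt{J^0},0,\dots,0)$. We obtain
$$
J^0=|\phi^0|^2,\qquad\|\phi^0_x\|_{Y^{k-1}}\le C(k,M,[\eta^0]_k). \tag{5.1}
$$
The vector $\phi^0$ may depend on $k$, which Proposition 8 allows.

**Step 1: the lifespan.** Consider a smooth solution whose data have size at most $M$ and satisfy $(\mathrm{RT}_M)$. As long as $t\le1$, the size is at most $2M$ and $(\mathrm{RT}_{2M})$ holds, Proposition 8 with $k=7$ bounds $\|\eta\|_{Z^5}$. By (3.4) and (3.5),
$$
\|\eta(t)-\eta(0)\|_{Z^3}\le Ct,\qquad\|F(t)-F(0)\|_{L^\infty}\le C\sqrt t .
$$
Hence neither condition can fail before a time depending only on $M$ and $M_7$. Up to that time, Proposition 8 bounds all higher norms.

**Step 2: local existence when $\inf J^0>0$.** For $0<\nu\le1$, consider
$$
\eta_t=F+\nu\eta_{xx}.
$$
By (3.4), $F$ loses one $x$-derivative in the scale $Z^k$. By Proposition 6(c),
$$
\|F-\tilde F\|+\|JV-\tilde J\tilde V\|\le C\|\eta-\tilde\eta\|_{H^1(X\times\mathbb R)} .
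$$
Recall that $F_s=-(JV)_x$, and that $e^{\nu t\partial^2}$ gains one $x$-derivative at cost $C(\nu t)^{-1/2}$ for $t\le1$. For short times, Duhamel's map therefore preserves a small closed ball of $L^\infty_tZ^3$ around $\eta^0$ and contracts in $L^\infty_tH^1$. The linear bound (3.4) propagates all higher norms. The solution continues as long as $\|\eta\|_{Z^5}$ and $1/\inf J$ stay bounded.

To obtain bounds uniform in $\nu$, take $\phi=\sqrt J$ and add $J\ge\frac12\inf J^0$ to the conditions in Step 1. In this step only, constants may depend on $\inf J^0$. The size bound then controls $\phi_x$ in $L^2\cap L^\infty$. The proof of Proposition 8 changes as follows.

- The expressions for $D\phi$ and $D\theta$ acquire bounded terms.
- The equation for $\Xi=(\xi,\xi_x,\psi)$ acquires $\nu\Xi_{xx}$.
- The equation for $\psi$ also acquires $2\nu\partial^k(\phi_x^2/\phi)$, where $\|\phi_x^2/\phi\|_{k-1}\le CQ$.

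Now $E$ is the integral of a uniformly positive quadratic form in $\Xi$, with coefficients Lipschitz in $x$. After one integration by parts, the new contributions to $E'$ are at most
$$
-c\nu\|\Xi_x\|^2+C\nu Q\|\Xi_x\|+CQ^2\le CQ^2 .
$$
The new term in the transport estimate for $\eta_s$ has a good sign. Step 1 thus gives a lifespan and bounds independent of $\nu$.

By these bounds, (3.4) and Proposition 6(c), the functions $\eta$, $u$ and all their $x$-derivatives are bounded and equicontinuous in $(t,x,s)$. Along a subsequence $\nu\to0$ they converge locally uniformly, while $J$ converges weak-$*$. Since (2.2) is linear in $J$, the limit solves (2.2)–(2.3) and inherits the bounds.

The limit is Lipschitz in time with values in every $Z^k$. By Proposition 6(c) and interpolation, $u$ is continuous with values in every $Y^k$. Hence the solution is smooth.

**Step 3: general data.** Replace $\bar h$ by $\bar h+\delta\ell$ and $\phi^0$ by $(\phi^0,\sqrt{\delta\ell'})$. This makes $\inf J^0>0$ and does not change the bound (5.1). For small $\delta$, the data have size at most $2M$ and satisfy $(\mathrm{RT}_{2M})$, by (3.5).

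Step 2 gives a local smooth solution. Step 1 bounds all its norms up to a time $T(M)$ independent of $\delta$, and (2.4) keeps $J\ge c\delta$. We can therefore repeat Step 2 until time $T(M)$. The same compactness argument lets us send $\delta\to0$.

Uniqueness follows from Proposition 9. ∎

## 6. Proofs of Theorems 1–3

### Proof of Theorem 1

**Existence.** Encode the data as in Section 2 with $\mathcal X=W^{15,1}$, and apply Theorem 4. By (2.4), $J$ remains zero on each $I_j$. The functions $f_j(t)=h(t,\cdot,s)$, $s\in I_j$, are therefore well defined and ordered, and they solve (1.2). The bound on $\eta$ in $Z^5$ gives the bound on $\mathcal N_{H^5}$.

**Uniqueness.** We show that every smooth solution of (1.2) comes, locally in time, from a smooth solution of (2.2)–(2.3).

Encode it at each time, using a fixed partition and a fixed $\lambda$. Call the result $h$, and let $u$ solve (2.2). By a *layer* we mean an interval $L_j$ or one of the two outer half-lines. On each closed layer $u_s=JAu_x$, so $u$ is smooth in $(x,s)$ there. By (1.2), the defect $e=F-h_t$ vanishes on every $I_j$.

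We claim that on each layer $e=J\omega$, where $\omega\in C_tH^k_{x,s}$ for all $k$ and $\omega$ vanishes at the finite endpoints. On the outer layers this follows from $J\ge1/2$.

On $L_j$, the function $J$ is independent of $s$, and $e_s=-(JV)_x-J_t$ has mean zero in $s$. If $\bar V$ is the mean of $V$ over $L_j$, it follows that
$$
e_s=-\big(J(V-\bar V)\big)_x .
$$
Since $u_s=JAu_x$, we can write $V-\bar V=J\gamma$, with $\gamma$ smooth and of mean zero in $s$. Thus $e_s=-J(2J_x\gamma+J\gamma_x)$, and integration in $s$ proves the claim.

On each layer, solve
$$
\sigma_t+V(t,x,\sigma)\sigma_x=\omega(t,x,\sigma),\qquad\sigma(0,x,s)=s
$$
by characteristics for a short time, and put $\sigma=s$ on each $I_j$. The map $(x,s)\mapsto(x,\sigma)$ is bi-Lipschitz and preserves each layer. On each layer, $\sigma-s\in C^1_tH^k_{x,s}$ for all $k$.

This change of labels preserves $\rho$, $\mu$ and the closedness of the forms (2.5). The function $h^\sharp=h(t,x,\sigma)$ satisfies
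$$
h^\sharp_t+Vh^\sharp_x=h_t+V\theta+J\omega=w ,
$$
with $V$ and the right side evaluated at $(t,x,\sigma)$. So $h^\sharp$ gives a smooth solution of (2.2)–(2.3) with the same interfaces.

Now take two smooth solutions of (1.2) that agree at some time, one of which satisfies (1.3). This construction and Proposition 9 show that they agree for a short time afterwards. By continuity they agree on their whole common interval. ∎

### Proof of Theorem 2

At each time, encode the interfaces with $\mathcal X=H^3$. Proposition 6(a) gives $\|u\|_{Y^2}\le C(M)$. The mean $\bar V_j$ of $V$ over $L_j$ therefore satisfies
$$
\|\bar V_j\|_{W^{1,\infty}}\le C(M).
$$
By uniqueness in Proposition 6, $\bar V_j$ does not depend on the choices made in the encoding, and it is weakly continuous in time.

On $L_j$ we have $J=d_j/|L_j|$. Integrating the first equation of (2.2) over $L_j$ gives
$$
\partial_td_j=F_{j+1}-F_j=-\partial_x(\bar V_jd_j).
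$$
Along the flow of $\bar V_j$, the gap $d_j$ is therefore multiplied by a factor between $e^{-Ct}$ and $e^{Ct}$. ∎

For separated interfaces on $\mathbb R$, our velocity is square integrable and Lipschitz in each fluid, and its traces lie in $H^2$. In particular it vanishes at infinity. It thus belongs to the uniqueness class of [3, Theorem 2.4], so Theorem 2 applies to the solutions constructed there.

### Proof of Theorem 3

Use the profile
$$
(\rho,\mu)(s)=(\rho_0,\mu_0)+\chi(s)(\rho_1-\rho_0,\ \mu_1-\mu_0),
$$
with $\bar h$ as in Section 2. For $t_0\in[0,T]$, represent $f(t_0)$ by $h=f(t_0)$ on $|s|\le1$ and by (2.6) outside, with a fixed large $\lambda$. On $|s|\le1$ we have $F=f_t$, so
$$
-\rho'-\mu'F=\chi'\big(\rho_0-\rho_1+(\mu_0-\mu_1)f_t\big).
$$
After enlarging $M$, all these configurations satisfy the hypotheses of Theorem 4 with $M/2$ in place of $M$. Let $T_0=T(M)$.

We prove by induction over the times $t_0=iT_0$ that, for $|s|\le1$, all $k$ and all $\alpha<1/2$,
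$$
|h^\epsilon-f|_k\le C_{k,\alpha}\epsilon^\alpha,\qquad|J^\epsilon|_k\le C_k\epsilon,\qquad J^\epsilon\ge\epsilon/C. \tag{6.1}
$$
At time zero, $h^\epsilon=f+\epsilon s$ and (6.1) holds.

Assume (6.1) at $t_0$. Define $h^\epsilon$ afresh for $|s|>1$ by (2.6), with $h^\epsilon(t_0,\cdot,-1)$ and $h^\epsilon(t_0,\cdot,1)$ in place of $g_1$ and $g_N$. This does not change the physical state. If $\eta$ represents $f(t_0)$, then
$$
[\eta^\epsilon-\eta]_k\le C\epsilon^\alpha,\qquad\mathcal D(t_0)\le C\epsilon^\alpha .
$$
By (3.5), $\eta^\epsilon$ satisfies the hypotheses of Theorem 4 for small $\epsilon$. Both solutions therefore exist until $\min(t_0+T_0,T)$, with all $Z^k$ norms bounded uniformly in $\epsilon$. By uniqueness in Theorem 1, the solution starting from $\eta$ represents $f$.

Proposition 9 gives $\|\xi\|+\|\xi_s\|\le C\epsilon^\alpha$ for $\xi=\eta^\epsilon-\eta$, and hence $\sup_s|\xi|_0\le C\epsilon^\alpha$. Interpolation with the uniform higher bounds gives the first estimate in (6.1), since $\alpha<1/2$ is arbitrary. The other two follow from the linear equation (2.4), whose coefficient is uniformly smooth in $x$. Thus (6.1) holds throughout this time interval, and finitely many steps reach $T$.

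Finally, $J^\epsilon\ge\epsilon/C$ makes $(x,s)\mapsto(x,h^\epsilon)$ bi-Lipschitz. The corresponding density, viscosity and velocity are therefore spatially Lipschitz, and they solve (1.1) by Section 2. ∎
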